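\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\Cl{{\rm Cl}}\def\Sel{{\rm Sel}}\def\Nm{{\rm Nm}}\def\Ht{{\rm Ht}}\def\pw{{\rm pw}}
\def\bx{\mathbf x}\def\fa{\mathfrak a}\def\ff{\mathfrak f}\def\O{\mathcal O}

\begin{document}
\title{The average size of the $3$-torsion in class groups\\ of monogenized cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, unconditionally, the average number of $3$-torsion ideal classes of monogenized cubic fields ordered by height. Over totally real (resp., complex) fields with no totally ramified prime, the average is $10/9$ (resp., $4/3$). In general it is a sum of two explicit Euler products. These values show that the altering effect of monogenicity, seen at the prime $2$, is absent from the first moment at the prime $3$. As a consequence, at least $35\%$ of totally real monogenized cubic fields have class number prime to $6$.
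\end{abstract}

\section{Introduction}

Bhargava, Hanke, and Shankar~\cite{BHS} discovered that the class group of a cubic field is sensitive to whether its ring of integers has a single generator. The mean number of nontrivial $2$-torsion classes over monogenized cubic fields is twice the mean over all cubic fields. Siad~\cite{Siad} extended this phenomenon to higher odd degrees. Bhargava, Shankar, and Swaminathan~\cite{BSS2} then bounded the second moment in the cubic case, which led to infinitely many cubic fields of $2$-rank one~\cite{BSSS}. All of this work concerns the prime $2$, where ideal classes correspond to orbits in a coregular representation. Odd torsion has been studied numerically~\cite{Yunus}, but to our knowledge its average over this family was not known to be finite for any odd prime.

In this paper we determine the average at the prime $3$; see Theorems~\ref{thm-main} and~\ref{thm-gen}. The proof rests on a new parametrization of $3$-torsion classes by the solutions of a system of congruences. We prove all the required tail estimates, so the results are exact averages.

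\subsection{Monogenized cubic number fields}

\subsubsection{The definition and the height function}
A separable monic cubic $f=x^3+ax^2+bx+c$ over $\Z$ or $\Z_p$ is \textbf{maximal} if adjoining a root $\theta$ of $f$ gives the maximal order of the resulting cubic algebra $K$. As in~\cite{BHS}, a \textbf{monogenized cubic field} is an irreducible maximal $f\in\Z[x]$, taken up to the translations $x\mapsto x+k$ with $k\in\Z$. Its class is determined by $I=a^2-3b$ and $J=-2a^3+9ab-27c$. Its discriminant is $\Delta=(4I^3-J^2)/27$, and its \textbf{height} is
\[\Ht(f)=\max\{|I|^3,J^2/4\}.\]

\subsubsection{Local conditions}
For each prime $p$, let $\Sigma_p$ be a nonempty, open and closed, translation-invariant set of maximal monic cubics over $\Z_p$. Assume that for all large $p$ it contains every $f$ with $p^2\nmid\Delta$. The monogenized cubic fields lying in every $\Sigma_p$ form a \textbf{large family}. Let $a_p$ be the proportion of $\Sigma_p$ on which $K$ is a totally ramified field, and let $b_p$ be the proportion on which this field is moreover cyclic.

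\subsection{Main result}

Write $\Cl_\ell(K)=\Cl(K)[\ell]$. The following is the previous work on this family.

\begin{theorem}[\cite{BHS,BSS2}]\label{thm-prev}
Over totally real (resp., complex) monogenized cubic fields ordered by height, $\#\Cl_2(K)$ has average $3/2$ (resp., $2$) and second moment at most $3$ (resp., $6$).
\end{theorem}

We prove the following.

\begin{theorem}\label{thm-main}
Order the monogenized cubic fields with no totally ramified prime by height. Then:
\begin{itemize}
\item[\rm(a)] the average size of $\Cl_3(K)$ over the totally real fields is $10/9$; and
\item[\rm(b)] the average size of $\Cl_3(K)$ over the complex fields is $4/3$.
\end{itemize}
\end{theorem}

This is a special case of a formula that also accounts for genus theory.

\begin{theorem}\label{thm-gen}
In any large family, the average size of $\Cl_3(K)$ over the fields of unit rank $u\in\{1,2\}$, ordered by height, is
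\[\prod_p(1+2b_p)+3^{-u}\prod_p(1+2a_p).\]
\end{theorem}

For the full family, the maximal cubics have density $1-p^{-2}$, and the totally ramified ones are the translates of Eisenstein polynomials. Hence $a_p=1/(p^2+p)$. We have $b_p=a_p$ for $p\equiv1\pmod3$ and $b_p=0$ for $p\equiv2\pmod3$, and $b_3=a_3/9$ by Serre's mass formula~\cite{Serre}. The two averages are approximately $1.28$ (totally real) and $1.69$ (complex). Markov's inequality and Theorem~\ref{thm-prev} now give:

\begin{corollary}
At least $85\%$ of totally real, and at least $65\%$ of complex, monogenized cubic fields have class number prime to $3$. At least $35\%$ of the totally real ones have class number prime to $6$.
\end{corollary}

\subsection{Comparison to class group heuristics}

The Cohen--Martinet heuristics exclude the prime $3$ for cubic fields, but a prediction can be read off from the quadratic resolvent $F=\Q(\sqrt\Delta)$. Put $h=\#\Cl_3(F)$. There are $(h-1)/2$ cubic fields with resolvent $F$ and no totally ramified prime, and each has $\#\Cl_3(K)=h/3$ by a theorem of Gerth~\cite{Gerth}. Cohen and Lenstra~\cite{CL} predict that $h-1$ and $(h-1)(h-3)$ have averages $3^{1-u}$ and $9^{1-u}$. So over all such cubic fields, ordered by discriminant, $\#\Cl_3(K)$ should have average $1+3^{-u}$. Theorem~\ref{thm-main} gives exactly this value in the thin monogenized family. This is consistent with the heuristics of Siad and Venkatesh, described in~\cite{BSS2}, which trace the anomaly at $2$ to a spin structure.

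\subsection{The idea of the proof}

Let $f$ have height about $T^6$; there are about $T^5$ such $f$. Suppose that $\delta\fa^3=\Z[\theta]$. Choose $\xi_1\in\fa$ and $\xi_2\in\fa^{-1}$ whose product is a \emph{linear} polynomial $U(\theta)$. Then $\delta\xi_1^3$ and $\delta^{-1}\xi_2^3$ are quadratic polynomials $P_1(\theta)$ and $P_2(\theta)$, and
\begin{equation}\label{eq-key}
P_1P_2-U^3=fL
\end{equation}
with $L$ linear. In \S\ref{sec-param} we solve \eqref{eq-key} using nine integers of size about $T$. Five are free, and the other four are determined by congruences to moduli of size about $T$. In \S\ref{sec-equi} we count the solutions by Weyl's inequality.

In \S\ref{sec-tail} we prove the tail estimates. The hardest one, for non-maximal $f$, uses a second parametrization, of triples of classes in a quadratic field. In \S\ref{sec-proof} we divide by the number of choices for $(\xi_1,\xi_2)$. The first product in Theorem~\ref{thm-gen} comes from this count, and the second from the classes $\delta\in\Q^\times$.

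Two features of the argument come from earlier work. The representation of torsion classes by short vectors, and by solutions of $y^2-Dz^2=4x^3$, is used in~\cite{BSTTTZ} and in~\cite{Sound,HBP}, respectively. Counting a sparse set that is defined by congruences modulo a varying leading coefficient is the strategy of~\cite{BSS1}.

Throughout, $X\lesssim Y$ means $X\ll_\varepsilon T^\varepsilon Y$ for every $\varepsilon>0$. We write $\lambda_i$ for successive minima.

\section{A parametrization of $3$-torsion classes}\label{sec-param}

In this section we attach solutions of \eqref{eq-key} to $3$-torsion classes (\S\ref{sec-flags}), put coordinates on the solutions (\S\ref{sec-coord}), and describe the integral ones (\S\ref{sec-int}). We then compute local masses (\S\ref{sec-mass}). Here $\{i,i'\}=\{1,2\}$.

\subsection{Selmer classes and flags}\label{sec-flags}

Let $f$ be maximal over $\Z$ or $\Z_p$, and let $R$ be the order generated by $\theta$. We identify elements of $K$ with polynomials of degree at most $2$. The functional $\tau(\alpha)={\rm Tr}(\alpha/f'(\theta))$ is the coefficient of $\theta^2$, and $R$ is self-dual for the pairing $\tau(xy)$.

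Let $\Sel(f)$ be the group of $\delta\in K^\times/K^{\times3}$ that have cube norm and generate the cube of an ideal. If $K$ is a number field, then
\begin{equation}\label{eq-sel}
\#\Sel(f)=3^u\,\#\Cl_3(K).
\end{equation}
For a representative $\delta$, put $\delta_1=\delta$ and $\delta_2=\delta^{-1}$, and define $\fa_i$ by $\delta_i\fa_i^3=R$. The lattices $\fa_1$ and $\fa_2$ are dual, and they carry the integral cubic forms $F_i(x)=\tau(\delta_ix^3)$. A \textbf{flag} is a pair of primitive vectors $\xi_i\in\fa_i\cap K^\times$ with $\tau(\xi_1\xi_2)=0$. It gives a solution $P_i=\delta_i\xi_i^3$, $U=\xi_1\xi_2$ of \eqref{eq-key}. Over $\Z$, this solution determines both the class and the flag.

Over $\Z$ we use the norms
\[\|x\|^2=\sum_{K\to\mathbb C}\frac{|\delta_ix^3|^{2/3}}{|f'(\theta)|}\qquad(x\in\fa_i\otimes\R).\]
They make $\fa_1$ and $\fa_2$ dual Euclidean lattices of covolume $1$. If $\Ht(f)<T^6$, we may translate so that the roots of $f$ are $O(T)$, and then
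\begin{equation}\label{eq-size}
\tau(\delta_ixyz)\ll T\|x\|\|y\|\|z\|\quad(x,y,z\in\fa_i),\qquad
\tau(\theta xy)\ll T\|x\|\|y\|\quad(x\in\fa_1,\ y\in\fa_2).
\end{equation}

\subsection{Coordinates}\label{sec-coord}

Consider quadruples $(f,P_1,U,c_1)$ in which $f$ is a separable monic cubic, $P_1,U\in K^\times$, $\deg U\le1$, and $\Nm(P_1)=c_1^3$. Put $P_2=U^3/P_1\in K$ and $c_2=\Nm(U)/c_1$. Let $m_i$ be the coefficient of $x^2$ in $P_i$. Write $U=v(x-\rho)$ and $N=m_1m_2$, so that $L=Nx+\ell$ in \eqref{eq-key}. Let $X$ be the variety of quadruples with $N\ne0$, modulo translation of $x$. It carries the form $\omega$ obtained by dividing $df\,dP_1\,dU/\Nm(P_1)$ by the measure on translations.

\begin{proposition}\label{prop-coord}
There are coordinates $\bx=(m_1,m_2,v,H_1,H_2,G_1,G_2)$ that identify $X$ with the open set $Nc_1c_2\Delta\neq0$ in affine $7$-space. They satisfy
\begin{gather}
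m_im_{i'}^2P_i=L^2+G_{i'}L+H_{i'}^3,\qquad NU=vL+H_1H_2,\label{eq-P}\\
v^2P_i(\rho)=c_iH_{i'},\qquad m_im_{i'}^2c_i=H_i^2H_{i'}-vG_{i'}H_i+v^2H_{i'}^2.\label{eq-c}
\end{gather}
Moreover, $\omega=\pm3\,d\bx/N^4$.
\end{proposition}

\begin{proof}
The expression $v^2P_i(\rho)$ is a resultant, so it is regular also at $v=0$. It suffices to check all identities on a dense open set. Evaluating \eqref{eq-key} at the two roots $\beta$ of $P_i$ gives
\[\Nm(P_i)\textstyle\prod_\beta L(\beta)=(v^2P_i(\rho))^3.\]
Define $H_{i'}$ by the first equation in \eqref{eq-c}. Then $m_im_{i'}^2P_i$ is a monic quadratic in $L$ with constant term $H_{i'}^3$, and this defines $G_{i'}$. Since $f(\rho)=-c_1c_2/v^3$, evaluating \eqref{eq-key} at $\rho$ gives $vL(\rho)=-H_1H_2$. The remaining two identities follow. Conversely, given $\bx$ and any $\ell$, define $P_i,U,c_i$ by \eqref{eq-P} and \eqref{eq-c}. Then $(P_1P_2-U^3)/L$ is a monic cubic $f$, and the same evaluations give $\Nm(P_i)=c_i^3$ and $\Nm(U)=c_1c_2$.

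Now consider the residue form $dP_1\,dP_2\,dU\,df\,dL/d(P_1P_2-U^3-fL)$. Eliminating $(P_2,L)$ gives $\pm df\,dP_1\,dU/\Nm(P_1)$, by Sylvester's determinant. Alternatively, eliminate $f$ and the leading coefficient of $L$. Let $\pi_i$ and $\upsilon$ be the values of $m_im_{i'}^2P_i$ and $NU$ at the root of $L$. We obtain
\[\pm\frac{dP_1\,dP_2\,dU\,d\ell}{d(\pi_1\pi_2-\upsilon^3)},\qquad\text{where}\quad dP_i=\frac{dm_i\,dG_{i'}\,d\pi_i}{m_im_{i'}^3},\quad dU=\frac{dv\,d\upsilon}N.\]
Finally, $d\ell/N$ is the measure on translations, and $d\pi_1\,d\upsilon/\pi_1=\pm3\,dH_1\,dH_2$.
\end{proof}

\subsection{Integral points}\label{sec-int}

\begin{lemma}\label{lem-cubic}
Let $(\xi_1,\xi_2)$ be a flag with $N\ne0$, and let $(\xi_i,\eta_i)$ be a basis of $\xi_{i'}^\perp\subset\fa_i$. Put
\[s_i=\tau(\delta_i\xi_i^2\eta_i),\quad j_i=\tau(\delta_i\xi_i\eta_i^2),\quad r_i=\tau(\delta_i\eta_i^3),\quad w_i=\tau(\theta\eta_i\xi_{i'}).\]
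After scaling $\eta_i$ by a unit, we have
\[H_i=s_i^2-m_ij_i,\qquad G_i=m_i^2r_i+3s_iH_i-s_i^3,\qquad H_{i'}=vs_i-m_iw_i,\]
and $2G_{i'}\equiv2(v^3+s_i^3)\pmod{m_i}$.
\end{lemma}

\begin{proof}
Take $i=1$ and put $V=\eta_1\xi_2$, a linear polynomial with leading coefficient $w_1$. The ideal $\xi_2\fa_1$ has norm $(c_2)$, and $\tau$ maps it onto the base ring. So $\langle U,V\rangle$ has index $(c_2)$ in $\langle1,\theta\rangle$, and we may scale so that the resultant $vV(\rho)$ equals $c_2$. The three equations are now algebraic identities, which we may check assuming $vH_1\neq0$.

We have $\eta_1/\xi_1=(w_1+c_2/U)/v$. Put $T_k=\tau(P_1c_2^k/U^k)$. Then $T_0=m_1$, and $T_1=H_2$ because $\tau(1/U)=-1/(vf(\rho))$. This gives the third equation. By \eqref{eq-P} and \eqref{eq-c},
\[m_1v^2P_2=NU^2+(vG_1-2H_1H_2)U+m_1c_2H_1.\]
For $k=2,3$ we have $\tau(P_1P_2/U^k)=0$, and hence $Nc_2T_{k-2}+(vG_1-2H_1H_2)T_{k-1}+m_1H_1T_k=0$. Using \eqref{eq-c}, we find
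\[m_1T_2=H_2^2-v^2H_1,\qquad m_1^2T_3=H_2^3-3v^2H_1H_2+v^3G_1.\]
The quantities $s_1^2-m_1j_1$ and $m_1^2r_1-3m_1s_1j_1+2s_1^3$ do not change when a constant is added to $\eta_1/\xi_1$. They therefore equal $(T_1^2-T_0T_2)/v^2=H_1$ and $(T_0^2T_3-3T_0T_1T_2+2T_1^3)/v^3=G_1$.

The coefficient of $x$ in $P_2$ is $(2\ell+G_1)/m_1$, and the coefficient of $x^2$ in $f$ is $(3\ell+G_1+G_2-v^3)/N$. Both are integral, so $2G_2\equiv2v^3+G_1\equiv2(v^3+s_1^3)\pmod{m_1}$.
\end{proof}

Let $p>3$, and let $\bx\in\Z_p^7$ have $N\ne0$. If $p$ divides both $m_1$ and $m_2$, put $\nu_p(\bx)=0$. Otherwise, let $\nu_p(\bx)$ be the number of $(s_1,s_2)\in\Z_p/m_1\times\Z_p/m_2$ such that, for both $i$,
\begin{equation}\label{eq-cong}
H_i\equiv s_i^2,\quad H_{i'}\equiv vs_i,\quad G_{i'}\equiv v^3+s_i^3\pmod{m_i},\qquad G_i\equiv3s_iH_i-s_i^3\pmod{m_i^2}.
\end{equation}
Integrating first over the $H_i$ and $G_i$ gives $\int\nu_p|\omega|_p=1-p^{-2}$. By Lemma~\ref{lem-cubic}, a flag with $p\nmid(m_1,m_2)$ has $\nu_p\ge1$. Call $\bx$ \textbf{good at $p$} if $\nu_p(\bx)>0$ and $p$ divides at most one of $v,H_1,H_2$.

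\begin{lemma}\label{lem-good}
Let $\bx\in X(\Q_p)$ be good at $p$. Then $\nu_p(\bx)=1$. After a translation, $f,P_1,P_2,U,L$ are integral and $U$ is primitive. If $f$ is maximal, then $\bx$ comes from a flag.
\end{lemma}

\begin{proof}
If $p\nmid N$, take $\ell=0$. If $p\mid m_1$, say, then $p\nmid vs_1$, so $s_1$ is unique; take $\ell=-s_1^3$. The integrality of $P_1,P_2,U$ follows from \eqref{eq-P} and \eqref{eq-cong}, since $\ell^2+G_1\ell+H_1^3\equiv(H_1-s_1^2)^2(H_1+2s_1^2)\equiv0\pmod{m_1^2}$. In both cases $U$ and $L$ are primitive, so $f$ is integral by Gauss's lemma.

Suppose that $f$ is maximal. At most one prime ideal divides $U$, and it has residue degree $1$. Since $P_1\mid U^3$ and $P_1$ has cube norm, $(P_1)=\mathfrak c^3$ with $\mathfrak c\mid U$. Take $\delta=P_1$ and $(\xi_1,\xi_2)=(1,U)$.
\end{proof}

\subsection{Local masses}\label{sec-mass}

For $f$ maximal over $\Z_p$, put $g_p(f)=1$ if $K$ is a ramified cyclic cubic field, and $g_p(f)=0$ otherwise. Let $\mu=d\xi_1\,d\xi_2/d\tau(\xi_1\xi_2)$ be the natural measure on orthogonal pairs. The flags of a class over $\Z_p$ have $\mu$-measure $(1-p^{-2})(1-p^{-3})$.

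\begin{lemma}\label{lem-mass}
Integration against $|\omega|$ over the points coming from flags is integration over $f$ modulo translation, followed by averaging over $\delta\in\Sel(f)$ and integration against $\mu$, multiplied by a mass. The mass is $|3|_p3^{g_p(f)}$ over $\Z_p$. Over $\R$, where we take $\delta=1$ and allow all orthogonal pairs, the mass is $3^{u+1}$.
\end{lemma}

\begin{proof}
Substituting $P_1=\delta\xi_1^3$ and $U=\xi_1\xi_2$ gives $dP_1\,dU/\Nm(P_1)=27\,d\mu$. Each $P_1$ comes from $\#\mu_3(K)$ values of $\xi_1$. Over $\R$ the mass is therefore $27/\#\mu_3(K)=3^{u+1}$. Over $\Q_p$ there are $\#\mu_3(\Q_p)$ choices of $c_1$, so the mass is $|27|_p\,\#\mu_3(\Q_p)\,\#\Sel(f)/\#\mu_3(K)$.

The group $\Sel(f)$ is the kernel of the norm map $R^\times/R^{\times3}\to\Z_p^\times/\Z_p^{\times3}$. These two groups have orders $\#\mu_3(K)/|27|_p$ and $\#\mu_3(\Q_p)/|3|_p$. The cokernel has order $3^{g_p(f)}$ by local class field theory.
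\end{proof}

\section{Counting solutions to the congruences}\label{sec-equi}

In this section we show that the solutions of \eqref{eq-cong} are equidistributed, with a power saving. Implied constants may depend on the complexity of the semialgebraic sets involved.

\begin{proposition}\label{prop-equi}
There are absolute constants $c,C>0$ with the following property. Let $6\mid q$ and $q\le Q$. Let $\bx^0\in\Z^7$ satisfy $v_p(m_i^0)<v_p(q)$ for all $p\mid q$ and both $i$. Let $\Omega\subset\R^7$ be a semialgebraic set on which
\[T\le|m_i|\le QT,\qquad|v|\le QT,\qquad|H_i|\le QT^2,\qquad|G_i|\le QT^3.\]
Then
\[\sum_{\substack{\bx\in\Omega\cap\Z^7\\ \bx\equiv\bx^0\,(q)}}\ \prod_{p\nmid q}\nu_p(\bx)=\int_\Omega|\omega|\ \prod_{p\mid q}\int_{\bx\equiv\bx^0}|\omega|_p\ \prod_{p\nmid q}(1-p^{-2})+O(Q^CT^{5-c}).\]
\end{proposition}

\begin{proof}
We may assume that $Q$ is less than a very small power of $T$. Write $m_i=d_in_i$ with $d_i=(m_i^0,q)$, so that $n_i$ is prime to $q$. Take $0\le s_i<|n_i|$, and substitute $H_i=s_i^2-n_ij_i$ and $G_i=n_i^2r_i+3s_iH_i-s_i^3$. The sum now counts integer points $(n_1,n_2,v,s_1,s_2,j_1,j_2,r_1,r_2)$ in a semialgebraic set of diameter $Q^{O(1)}T$. They lie in a union of classes modulo $q$ of density $d_1d_2q^{-7}$, and they satisfy $(n_1,n_2)=1$ and
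\[n_ij_i\equiv s_i^2-vs_{i'},\qquad n_i^2r_i\equiv E:=v^3+s_1^3+s_2^3-3vs_1s_2\pmod{n_{i'}}.\]

Cover the set by cubes of side $T^{999/1000}$. In a cube, fix $n_1,n_2$ and a class modulo $q$. We must then count the $(v,s_1,s_2)$ for which the point
\[\Bigl(\frac{\overline{qn_i}\,(s_i^2-vs_{i'})}{n_{i'}},\ \frac{\overline{qn_i^2}\,E}{n_{i'}}\Bigr)_{i=1,2}\in(\R/\Z)^4\]
lies in a given box. Here a bar denotes an inverse modulo the denominator.

Pair this point with a nonzero frequency $(k_i,h_i)_i$ of size at most $T^{1/100}$. If $(h_1,h_2)\neq0$, the phase is cubic in $v$, and its leading coefficient has exact denominator between $T^{9/10}$ and $T^{21/10}$. Otherwise some $k_i\neq0$, and the phase is quadratic in $s_i$ with leading denominator between $T^{9/10}$ and $T^{11/10}$. By Weyl's inequality~\cite[Lemma 2.4]{Vaughan}, a sum of length $M$ whose phase has degree $d$ and leading denominator $b$ is
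\[\ll M^{1+\varepsilon}(b^{-1}+M^{-1}+bM^{-d})^{2^{1-d}}.\]
In both cases this saves a factor $T^{1/10}$. By the Erd\H os--Tur\'an--Koksma inequality, the discrepancy is $O(T^{-1/100})$. So the four congruences have density $(n_1n_2)^{-2}$ in the cube, with relative error $Q^{O(1)}T^{-1/200}$.

Now sum over coprime $n_1,n_2$ and over the cubes. Those meeting the boundary contribute $Q^{O(1)}T^{5-1/1000}$. We have $dj_i\,dr_i=dH_i\,dG_i/|n_i|^3$, and $s_i$ ranges over an interval of length $|n_i|$. The main term is therefore $(d_1d_2)^4q^{-7}\prod_{p\nmid q}(1-p^{-2})\int_\Omega d\bx/N^4$. This is the asserted one, since the factor $3$ in $\omega$ cancels by the product formula.
\end{proof}

\section{Tail estimates}\label{sec-tail}

In this section we bound the contributions of polynomials with a small quadratic resolvent (\S\ref{sec-quad}), of classes with skew lattices (\S\ref{sec-cusp}), and of non-maximal polynomials (\S\ref{sec-nonmax}).

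All $f$ here are integral, monic, and irreducible, with $\Ht(f)<T^6$, and are taken up to translation. Write
\[J^2-4I^3=-27\Delta=n^2D,\]
where $n\ge1$ and $D$ is a fundamental discriminant or $1$. The index of $\Z[\theta]$ divides $n$, as does every prime $p>3$ with $p^2\mid\Delta$. Let $h_3(D)=\#\Cl_3(\Q(\sqrt D))$, and let $\pw(n)$ be the powerful part of $n$.

\begin{lemma}\label{lem-coh}
The number of classes in $K^\times/K^{\times3}$ whose valuations are divisible by $3$ at all primes not dividing $3\Delta$ is $\lesssim h_3(D)$.
\end{lemma}

\begin{proof}
These classes form the $H^1$, with restricted ramification, of ${\rm Res}_{K/\Q}\mu_3$. Its composition factors are the quadratic characters attached to $-3$, $D$, and $-3$. The $H^1$ of each factor injects into the group of cubic characters of the corresponding field that are unramified outside $3\Delta$. Now apply class field theory.
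\end{proof}

\begin{lemma}\label{lem-gen}
Let $x_1,x_2$ be a reduced basis of a lattice in a normed plane. Let $\phi\ne0$ be an integral cubic form on the lattice, with content $\kappa$ and supremum $\|\phi\|$ on the unit ball. Let $1\le M\le T^{O(1)}$. Then there is a vector $x=x_2+kx_1$, outside any given line, such that $\|x\|\lesssim\lambda_2$, $|\phi(x)|\gg\|\phi\|\lambda_2^3$, and the part of $\phi(x)/\kappa$ supported on primes dividing $M$ is $O(1)$.
\end{lemma}

\begin{proof}
The lower bound holds on a subinterval of $0\le k\le T^\varepsilon\lambda_2/\lambda_1$ of proportional length. Restrict $k$ to a class modulo a fixed power of $6$ on which the $2$- and $3$-parts are bounded. Each other prime dividing $M$ excludes at most three residues. Inclusion--exclusion then leaves many values of $k$, because $4^{\omega(M)}=T^{o(1)}$.
\end{proof}

\subsection{Polynomials with a small quadratic resolvent}\label{sec-quad}

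\begin{proposition}\label{prop-tail}
The sum of $h_3(D)\,\pw(n)^{5/6}$ over the $f$ with $|D|\ll T^6/Y^2$ is $\lesssim T^5Y^{-1/18}$.
\end{proposition}

\begin{lemma}\label{lem-tail}
For fixed $n$, the sum of $h_3(D)$ over the $f$ with $D\ne1$ and $|D|\asymp Z^4$ is
\[\lesssim\min\{TZ^2+Z^{10/3}n^{1/6},\ Z^6\}.\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-tail}]
We may assume that $|D|\asymp Z^4=T^6/Y^2$, so that $n\ll Y\ll T^3$. For $a\ge0$ we have $\sum_{n\ll Y}n^a\pw(n)^{5/6}\ll Y^{4/3+a}$. By the lemma, the terms with $D\neq1$ contribute
\[\lesssim T^5Y^{-1/6}+Y^{4/3}\min\{T^4/Y,\,T^9/Y^3\}\ll T^5Y^{-1/6}+T^{5-1/6}.\]
If $D=1$, then $(J-n)(J+n)=4I^3$. The terms with $I\ne0$ contribute $\lesssim T^2\cdot T^{5/2}$, and those with $I=0$ contribute $O(T^4)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-tail}]
Let $\O$ be the ring of integers of $F=\Q(\sqrt D)$, and put $z(\alpha)=(\alpha-\bar\alpha)/\sqrt D$. The element $\alpha_1=(J+n\sqrt D)/2$ has norm $I^3$. It is not a cube, since $f$ is irreducible. The asserted bound increases with $T$ and $n$. So we may assume that $\alpha_1$ is \emph{primitive}, meaning that it is not divisible by the cube of a rational prime, and that $\max(|\alpha_1|,|\bar\alpha_1|)\asymp T^3$. Put $Y=T^3/Z^2\gg1$.

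Let $t$ be the product of the rational primes above which $\alpha_1$ has a valuation not divisible by $3$. These primes split in $F$ and divide $n$. To $\alpha\in F^\times$ we attach the lattice $\{\xi:\alpha\xi^3\in\O\}$, with the norm $\max(|\alpha\xi^3|,|\bar\alpha\bar\xi^3|)^{1/3}$. Its primitive vectors give the primitive elements of the class of $\alpha$ modulo cubes.

\medskip\noindent\emph{Step 1: the number of $\alpha_1$.}
For given $D$, the class of $\alpha_1$ has $\lesssim h_3(D)$ possibilities. In each class, $z(\alpha\xi^3)=n$ is an irreducible cubic Thue equation, which has $O(3^{\omega(n)})$ primitive solutions~\cite{BoSch}. Since $\sum_{|D|\ll Z^4}h_3(D)\ll Z^4$ by~\cite{DH}, there are $\lesssim Z^4$ elements $\alpha_1$. As $h_3(D)\lesssim Z^2$, this proves the bound $Z^6$.

Alternatively, fix $I\neq0$. By primitivity, the congruence $J^2\equiv4I^3\pmod{n^2}$ leaves $\lesssim(n,I)$ residue classes. Also $J$ lies in two intervals of length $O(n^2Z^4/T^3)$. So the number of $\alpha_1$ is
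\[\lesssim\min\{T^2+Z^4/T,\ Z^4\}\ll TZ^2+Z^{10/3}.\]

At least $h_3(D)$ classes $\alpha_2$ modulo cubes generate the cube of an ideal. Put $\alpha_3=(\alpha_1\alpha_2)^{-1}$ modulo cubes. By the last display, we may discard the classes $\alpha_2\in\{1,\alpha_1,\alpha_1^{-1}\}$. It remains to count triples in which the three classes are nontrivial and distinct.

\medskip\noindent\emph{Step 2: invariants of a triple.}
Take representatives $\alpha_i\in\O$ with norms $x_i^3$ and product $\pi^3$. Choose cube roots $e_i$ of the $\alpha_i$ with product $\pi$, and put $\bar e_i=x_i/e_i$. For $\{i,j,k\}=\{1,2,3\}$, the element $e_i^2\bar e_j\bar e_k=\alpha_i\bar\pi/x_i$ lies in $\O$. Define the integers
\[z_i=z(\alpha_i)\neq0,\qquad m=z(\pi),\qquad w_i=z(e_i^2\bar e_j\bar e_k),\qquad N=m^3-z_1z_2z_3,\]
so that $z_1=n$. Expanding in the $e_i$ and $\bar e_i$ gives
\begin{equation}\label{eq-x}
Nx_i=mw_i^2-z_iw_jw_k.
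\end{equation}
If $w_i=w_j=0$, then $\alpha_i/\bar\alpha_i=\alpha_j/\bar\alpha_j$, and two of the classes coincide. So at most one $w_i$ vanishes. We need two further facts, valid when $N\neq0$.

(A) \emph{The data $(z_1,z_2,z_3,m,w)$ determine $D$ and the $\alpha_i$, and $D$ is homogeneous of degree $6$ in $w$.} Replace $\sqrt D$ by an indeterminate $X$ in $\alpha_i$ and $\pi$, obtaining linear polynomials $A_i$ and $\Pi$. Then $4(\Pi^3-A_1A_2A_3)=(X^2-D)y$, where $y$ is linear in $X$ with leading coefficient $N/2$. Evaluating at the root of $A_i$ gives $NA_i=z_iy-w_i^3$. Evaluating at the root of $y$ then gives $N\Pi=my-w_1w_2w_3$. So the values of $y$ at $\pm\sqrt D$, which differ by $N\sqrt D$, are the roots of the quadratic $\bigl((my-w_1w_2w_3)^3-\prod(z_iy-w_i^3)\bigr)/y$.

(B) \emph{The form $\Theta(k)=\sum z_ik_i^3-3mk_1k_2k_3$ has no nonzero rational zero $k$ with $k\cdot w=0$.} Put $b=(e_2\bar e_3,e_3\bar e_1,e_1\bar e_2)$. Then $b\times\bar b=-w\sqrt D$, so $b$ and $\bar b$ span $w^\perp$. Now $\sqrt D\,\Theta(k)$ is the difference of the circulant determinants of $(e_ik_i)_i$ and $(\bar e_ik_i)_i$. Multiplicativity of circulants gives
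\[\Theta(\xi b+\xi'\bar b)=ND(\xi^3+\xi'^3).\]
Since $b/b_1\in F^3$, a rational zero yields $\eta\in F^\times$ such that $\eta^3/(\alpha_2\bar\alpha_3)$ has trace zero. An element with trace zero and cube norm is a cube, so $\alpha_2$ and $\alpha_3$ would lie in the same class.

\medskip\noindent\emph{Step 3: the choice of representatives.}
The lattices attached to $\alpha_2$ and $\alpha_3$ have covolumes $\asymp Z^2$ and $\asymp tZ^2$. Write $\{2,3\}=\{s,g\}$, where the lattice with index $s$ has the larger ratio $\lambda_2/\lambda_1$. Choose $\alpha_s$ from a shortest vector, and let $\alpha_g$ vary through its lattice. Then $m$ and $w_1$ are linear forms on that lattice, and $N$ is a cubic form:
\[D^{3/2}N=(e_1e_se_g-\bar e_1\bar e_s\bar e_g)^3-(\alpha_1-\bar\alpha_1)(\alpha_s-\bar\alpha_s)(e_g^3-\bar e_g^3).\]
Regard the right side as a cubic in $(e_g,\bar e_g)$. Outside characteristic $3$, its coefficients all vanish only if $e_1=\bar e_1=0$ or $e_s=\bar e_s=0$. So at every place its largest coefficient has absolute value
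\begin{equation}\label{eq-coef}
\asymp\max(|\alpha_1|,|\bar\alpha_1|)\max(|\alpha_s|,|\bar\alpha_s|),
\end{equation}
with equality at primes $p>3$.

The form $N$ has nonzero resultant with $m$, because $z_g$ is irreducible. It has nonzero resultant with $w_1$ by \eqref{eq-x}. Apply Lemma~\ref{lem-gen} to $N$, with $M$ equal to $6n$ times the absolute values of these resultants, and require $m\ne0$. Put $E_i=\max(|e_i|,|\bar e_i|)$, $B=E_2E_3/Z^2$, and $W_i=E_iTB$. We obtain
\[B\lesssim\sqrt t,\qquad z_i\ll E_i^3/Z^2,\qquad m\ll TB,\qquad w_i\ll W_i,\qquad|N|\gtrsim(TB)^3.\]
Moreover $N=N_0N_1$, where $N_1$ is prime to $6nmw_1$ and $N_0$ is at most a constant times the content of the form $N$. We fix the dyadic sizes of $E_2$ and $E_3$.

\medskip\noindent\emph{Step 4: lattices containing $w$.}
Modulo $N_1$, equation \eqref{eq-x} gives $w\equiv w_1(1,\rho,\rho')$ with $z_1\rho^3\equiv z_2$ and $z_1\rho\rho'\equiv m$. So $w$ lies in one of $\lesssim1$ lattices of index $N_1^2$. We have $\Theta(k)\equiv0\pmod{N_1}$ whenever $k_1+\rho k_2+\rho'k_3\equiv0$. Hence $\Theta$ takes values in $N_1^{-2}\Z$ on the dual lattice.

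Next we examine the content of the form $N$; let $\kappa$ be its valuation at $p$. By \eqref{eq-coef} and primitivity, $\kappa=O(1)$ for $p\le3$, and $\kappa=0$ for unramified $p>3$ not dividing $t$.

Suppose that $p>3$ divides $t$. Let $(a_i,\bar a_i)$ be the valuations of $\alpha_i$ at the two primes above $p$. For $i=1,2,3$ these may be taken congruent to $(1,2)$, $(0,0)$, $(2,1)$ modulo $3$, and each pair has minimum less than $3$. If $g=2$, then \eqref{eq-coef} gives $\kappa=\min(a_1,\bar a_1)+\min(a_3,\bar a_3)$. If $g=3$, it gives $\kappa\le\min(a_1,\bar a_1)+2$. In that case $\kappa=4$ forces $a_1\geq4$ and $a_2\ge3$, as one sees from the coefficient $\alpha_1\alpha_2-\alpha_1\bar\alpha_2-\bar\alpha_1\alpha_2$ of $\bar e_3^3$. Taking valuations in the definitions of $z_i,m,w_i$ yields the following lower bounds.
\[\begin{array}{l|c|c|cccc}
\text{case}&v_p(z_1,z_2,z_3,m)&v_p(w)&\kappa&\gamma&\iota&\beta\\\hline
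\kappa\le2&(1,0,1,1)&(1,1,1)&2&2&3&3\\
\kappa=3,\ \max(a_1,\bar a_3)\ge4&(1,0,1,1)&(2,1,2)&3&2&5&5\\
\kappa=3,\ a_1=\bar a_3=1&(1,1,1,1)&(1,1,1)&3&3&4&5\\
\kappa=4,\ g=2&(2,0,2,2)&(2,2,2)&4&4&6&6\\
\kappa=4,\ g=3&(2,0,1,1)&(3,2,2)&4&2&7&7
\end{array}\]
Here $p^\gamma$ is the index of the resulting condition on $(z_2,z_3,m)$. The vector $w$ lies in one of $O(1)$ lattices of index $p^\iota$, and $\Theta$ takes values in $p^{-\beta}\Z_p$ on their duals.

Only the third row needs comment. There $z_1/p$ and $z_3/p$ are units, so $p^3\mid N$ forces $p\mid z_2$. Since $p$ divides $x_1$ and $x_3$, the right side of \eqref{eq-x} is divisible by $p^4$ for $i=1,3$. So the reduction of $w/p$ modulo $p$ lies on one of at most three planes: it satisfies $(z_3/z_1)w_1^3=w_3^3$ if $p^2\nmid m$, and $w_2w_3=0$ otherwise. In every row,
\begin{equation}\label{eq-ineq}
\gamma\ge2,\qquad1+2\kappa\le\gamma+\iota,\qquad\beta\le2\kappa-1.
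\end{equation}

Finally, suppose that $p>3$ is ramified and $\kappa>0$. The discriminant of the form $z_g$ has valuation $1$, so $z_g$ is not a multiple of a cube modulo $p$. Hence $p$ divides the form $m$. By primitivity, $\alpha_1$ and $\alpha_s$ then both have valuation $3$ at the prime above $p$. So $p\mid n$ and $\kappa=2$, and the first row applies, possibly with $z_2$ and $z_3$ exchanged.

All the primes in question divide $n$. We may therefore fix them, together with their rows, at a cost $\lesssim1$.

\medskip\noindent\emph{Step 5: the count.}
There are $\ll TZ^2B^4\prod p^{-\gamma}$ triples $(z_2,z_3,m)$. For each of them, $w$ lies in one of $\lesssim1$ lattices $\Lambda$. The volume of the box $|w_i|\ll W_i$, divided by the covolume of $\Lambda$, is
\[\mathcal E\lesssim\frac T{YB^2}\prod p^{2\kappa-\iota}.\]
If the points of $\Lambda$ in the box lie on a line, then by (A) at most two of them give a fundamental discriminant. Otherwise there are $\ll\mathcal E(1+1/\lambda)$ points, where $\lambda$ is the least value of $\max|k_i|W_i$ over nonzero $k$ in the dual lattice.

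Suppose that $\lambda$ is less than a small constant and that a solution $w$ exists. Then the minimizing $k$ has $k\cdot w=0$, so $\Theta(k)\ne0$ by (B). Thus
\[N_1^{-2}\textstyle\prod p^{-\beta}\le|\Theta(k)|\ll\lambda^3Z^{-2}(TB)^{-3},\qquad\text{whence}\qquad\lambda^{-3}\lesssim YB^3\prod p^{\beta-2\kappa}.\]
Multiply these bounds together, and use $B\lesssim\sqrt t$ and \eqref{eq-ineq}. The three terms $1$, $\mathcal E$, and $\mathcal E/\lambda$ contribute $\lesssim TZ^2$, $\lesssim Z^4/T$, and $\lesssim Z^{10/3}t^{1/6}$. Since $Z^{2/3}\ll T$ and $t\le n$, the lemma follows.
\end{proof}

\subsection{Classes with skew lattices}\label{sec-cusp}

Call $\delta\in\Sel(f)$ \textbf{rational} if it has a representative in $\Q^\times$.

\begin{proposition}\label{prop-cusp}
Let $\lambda\le1\le Y\le T$. Consider the pairs $(f,\delta)$ with $f$ maximal, $|D|\ge T^6/Y^2$, $\delta$ not rational, and $\min_i\lambda_1(\fa_i)\le\lambda$. Their number is $\lesssim Y^{O(1)}(T^5\lambda+T^4)$.
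\end{proposition}

\begin{proof}
In this proof $\lesssim$ also absorbs powers of $Y$. Replacing $\delta$ by $\delta^{-1}$ if necessary, we may assume that the minima $a\le c\le b$ of $\fa_1$ satisfy $c\gg1$. Then $abc\asymp1$ and $a\ll\lambda$. Fix the dyadic sizes of $a,b,c$, and let $\xi_1$ be a shortest vector of $\fa_1$.

\medskip\noindent\emph{Case 1: $m_1=F_1(\xi_1)\ne0$.}
The lattice $\xi_1^\perp\subset\fa_2$ has minima $\asymp1/b$ and $\asymp1/c$. We claim that the restriction of $F_2$ to it has content $\lesssim1$ and supremum $\gtrsim T$. Indeed, if $p>3$ is not totally ramified, then $F_2$ is smooth or cuspidal modulo $p$, so it contains no line. At the remaining primes and at infinity, $F_2$ becomes the Fermat cubic over the algebraic closure. The change of variables costs at most a bounded power of $p$, or of $Y$ at infinity. The product of the remaining primes is $O(Y)$, and the claim follows.

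Lemma~\ref{lem-gen} now gives a flag with $\|\xi_2\|\lesssim1/c$, $|m_2|\gtrsim T/c^3$, and $(m_1,m_2)\lesssim1$. In Lemma~\ref{lem-cubic} we may take $\|\eta_1\|\lesssim b$ and $\|\eta_2\|\ll1/b$. By \eqref{eq-size},
\begin{gather*}
m_1\lesssim Ta^3,\qquad s_1\lesssim Ta^2b,\qquad m_2\lesssim T/c^3,\qquad s_2,v\lesssim Ta/c,\\
j_1\lesssim Tab^2,\qquad r_1\lesssim Tb^3,\qquad w_1\lesssim Tb/c,\qquad r_2\lesssim T/b^3.
\end{gather*}
The bounds in the first line are $\gg1$, because $m_1m_2\neq0$ and $\xi_1$ is not an eigenvector of $\theta$.

Fix $m_1$. There are $\lesssim T^4a^3c^{-6}$ choices for $(m_2,v,s_1,s_2)$. By Lemma~\ref{lem-cubic}, each of $j_1,r_1,w_1$ then lies in $\lesssim1$ classes modulo $m_2$, which leaves $\lesssim bc^2\cdot b^3c^3\cdot bc^2$ choices. These determine $j_2$, and they confine $r_2$ to $\lesssim1$ classes modulo $m_1$, which leaves $\lesssim Ta^3c^3/|m_1|$ choices. All these data determine $\bx$, and hence $(f,\delta)$. Summing over $m_1$ gives a total of $\lesssim T^5a^6b^5c^4\ll T^5a$.

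\medskip\noindent\emph{Case 2: $m_1=0$.}
Now $P_1$ is a rational multiple of a primitive polynomial $P=p_1\theta+p_0$, with $p_1\ne0$ since $\delta$ is not rational. The pair $(f,P)$ leaves $\lesssim1$ choices for $\delta$. We have $\Nm(P)=y^3$ for an integer $y$, and $\Pi=\max(|p_0|,T|p_1|)\lesssim a^3T^3$. We count all translates $f$ with roots $O(T)$, so each pair is counted $\gg T$ times.

In a dyadic range of $\Pi$ there are $O(\Pi^2/T)$ polynomials $P$. Since $y^3\equiv p_0^3\pmod{p_1}$ and $y-p_0\ll T|p_1|$, there are $\lesssim T$ values of $y$. Two polynomials $f$ with the same $P$ and $y$ differ by $P$ times an integral linear polynomial, so there are $\ll(1+T^2/\Pi)(1+T^3/\Pi)$ of them. Dividing by $T$, the total is $\lesssim T^2\Pi+T^4\lesssim T^5\lambda+T^4$.
\end{proof}

\subsection{Solutions above a non-maximal polynomial}\label{sec-nonmax}

\begin{proposition}\label{prop-nonmax}
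Fix $f$. Consider the points of $X(\Q)$ above $f$ that, at each prime $p$, either come from a flag or are good at $p$. There are $\lesssim h_3(D)\,\pw(n)^{5/6}$ pairs $(\delta,\fa)$, with $\fa\subset K$ a lattice of covolume $1$ for the norm attached to $\delta$, having the following property. Each such point has the form $P_1=\delta\xi_1^3$, $U=\xi_1\xi_2$ for one of these pairs, with $\xi_1$ primitive in $\fa$ and $\xi_2$ primitive in its dual.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem-good} and~\ref{lem-coh}, there are $\lesssim h_3(D)$ choices for the class $\delta$ of $P_1$. Fix $\delta$; we define $\fa$ one prime at a time. Where $f$ is maximal, take the ideal $\fa_1$.

At any other prime $p$, the point is good. Let $p^e$ be the index of $R=\Z_p[\theta]$ in the maximal order. By symmetry, assume that $j=v_p(c_1)\le v_p(c_2)$. We construct an order $R'\supset R$ of index $p^j$ whose dual contains $U$, and we take $\fa\otimes\Z_p=\xi_1R'$. This lattice has the required properties. It is determined by $R'$ and $P_1R'$ up to at most $27$ choices, because $\#(K^\times/R'^\times)[3]\le27$. If $j=0$, we take $R'=R$, and then $P_1R'=R$.

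Let $j>0$. Then $p\nmid v$, since $U$ is a primitive nonunit, and so $p\nmid H_1H_2$ by \eqref{eq-c}. Thus $L(\rho)$ is a unit and $v_p(P_1(\rho))=j$. Put $\mathfrak m=(p^j,x-\rho)\subset\Z_p[x]$, and let $\ff$ be its image in $R$. We have $P_1,P_2,U\in\mathfrak m$, and \eqref{eq-key} gives $f\in\mathfrak m^2$. Write $f(\rho+y)=y^3+f_2y^2+f_1y+f_0$. The dual of $\ff$ is
\[R'=R+\Z_p\,\Nm(U)/(p^jU).\]
This is the cubic ring of the binary form with coefficients $(p^j,f_2,f_1/p^j,f_0/p^{2j})$. If that form has content $p^h$, then $e\ge j+2h$.

The ring $R'$ depends only on $j$ and on $\rho$ modulo $p^j$. Since $p^{2j}\mid f(\rho)$, the number $\rho$ is within $p^{-2j/3}$ of a root of $f$. This leaves $O(p^{\lfloor j/3\rfloor})$ choices.

Next, $U^2/P_1=P_2/U$ lies in $R'$. Expanding $P_1$ in powers of $U$ then shows that $p^jU$ and $p^{2j}$ lie in $P_1R'$. So $\ff^2\subset P_1R'$, and $P_1R'$ depends only on the image of $P_1$ in $\mathfrak m/\mathfrak m^2\cong(\Z/p^j)^2$, up to units. By \eqref{eq-key}, this image is a primitive linear factor of the image of $f$ in $\mathfrak m^2/\mathfrak m^3$. The latter is a binary quadratic form over $\Z/p^j$ of content $p^h$, so it has $O(p^{\lfloor(j+h)/2\rfloor})$ such factors.

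Summing over $j$, we obtain $O(1)$ lattices if $e=1$, and $O(ep^{5e/6})$ lattices in general.
\end{proof}

\section{The average size of the $3$-torsion}\label{sec-proof}

In this section we count flags in two ways: class by class (\S\ref{sec-class}), and by their coordinates (\S\ref{sec-second}). Comparing the two counts proves the main theorems (\S\ref{sec-end}).

Fix a large family and $u$. Let $\mathcal F$ be the set of its members of unit rank $u$ with $T^6/2\le\Ht(f)<T^6$. Let $V\asymp T^5$ be the volume of the corresponding set of real cubics modulo translation. Put
\[Y=T^\sigma,\qquad A=Y^{C_1},\qquad A'=A^{C_2},\]
where we first choose $C_1$ large, then $C_2$ large, and then $\sigma>0$ small.

Let $P$ be a large constant, let $S$ be the set of primes up to $P$, and let $k$ be large in terms of $P$. We write $o_P(1)$ for a quantity that tends to $0$ when $T\to\infty$ and then $P\to\infty$. A flag has \textbf{size $A$} if $A<\|\xi_i\|\le2A$ for both $i$. It is \textbf{admissible} if in addition:
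\begin{itemize}
\item $|m_i|\ge A^3T/P$ for both $i$;
\item $v_p(m_i)<k$ for all $p\in S$ and both $i$; and
\item no prime outside $S$ divides both $m_1$ and $m_2$.
\end{itemize}
Let $\mathcal N$ be the number of admissible flags, summed over $f\in\mathcal F$ and $\delta\in\Sel(f)$. Let $\mathcal C$ be the number of such pairs $(f,\delta)$ with $\delta$ not rational. Put $c_0=18\pi^2/(\zeta(2)\zeta(3))$.

\subsection{Counting flags class by class}\label{sec-class}

\begin{lemma}\label{lem-unif}
A lattice of rank $3$ and covolume $1$ has $O(A^4)$ flags of size $A$.
\end{lemma}

\begin{proof}
If $\lambda_3\ll A$, there are $O(A^3)$ vectors $\xi_1$. Each $\xi_1^\perp$ has covolume greater than $A$, so it contains $O(A)$ primitive vectors of norm at most $2A$. The same argument applies to the dual lattice. In the remaining case, $\xi_1$ and $\xi_2$ each lie in the span of the two shorter vectors of dual reduced bases. Orthogonality then forces one of them to be the shortest basis vector, which has norm $O(1)$.
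\end{proof}

\begin{proposition}\label{prop-first}
We have $\mathcal N=(1+o_P(1))\,c_0A^4\mathcal C+o(A^4T^5)$.
\end{proposition}

\begin{proof}
Call $(f,\delta)$ \emph{typical} if $\delta$ is not rational, $|D|\ge T^6/Y^2$, and $\lambda_1(\fa_i)\ge A^{-1/100}$ for both $i$. By Lemma~\ref{lem-coh} and Propositions~\ref{prop-tail} and~\ref{prop-cusp}, there are $o(T^5)$ other pairs, apart from the rational classes with $|D|\ge T^6/Y^2$. By Lemma~\ref{lem-unif} these pairs are negligible.

Those rational classes have no admissible flag. Indeed, we may take $\delta$ to be an integer of size $O(Y^2)$ with $\delta\fa_i\subset R$ for both $i$. Then $\tau(\delta\xi_i)\ll Y^{O(1)}A/T$ must vanish. So both $\xi_i$ are linear in $\theta$, orthogonality makes one of them constant, and $m_1m_2=0$.

Now fix a typical pair. Only $O(A^{14/5})$ of the vectors $\xi_1$ are orthogonal to a nonzero vector of norm at most $A^{1/4}$. For every other $\xi_1$, the lattice $\xi_1^\perp$ has a basis of norm $O(A^{3/4})$. It therefore contains
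\[\frac{3\pi A^2}{\zeta(2)\|\xi_1\|}+O(A^{3/4}\log A)\]
vectors $\xi_2$. Summing over primitive $\xi_1$ gives $(1+o(1))c_0A^4$ flags of size $A$.

It remains to bound the inadmissible ones. The form $F_i$ has supremum $\asymp T$ on the unit ball, and its content divides $6$. So the first two conditions fail for a proportion $o_P(1)$ of the vectors $\xi_i$, each of which has $O(A)$ partners.

For the third condition, let $p>P$. The form $F_2$ can vanish on $\xi_1^\perp$ modulo $p$ only if $p$ is totally ramified, so that $p\ll Y$, and then only for $O(1)$ directions of $\xi_1$ modulo $p$. Otherwise $p\mid m_2$ holds for a proportion $O(1/p+A^{-1/4})$ of the $\xi_2$. So each $p\le A^{1/10}$ divides both $m_1$ and $m_2$ for a proportion $O(p^{-2})$ of the flags. Each $m_1\ne0$ has $O(\log T)$ larger prime factors, and together they affect a proportion $O(A^{-1/10}\log T)$.
\end{proof}

\subsection{Counting flags by their coordinates}\label{sec-second}

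\begin{proposition}\label{prop-second}
We have $\displaystyle\mathcal N=(1+o_P(1))\,c_0A^4\cdot3^uV\prod_p\int_{\Sigma_p}3^{g_p(f)}\,df$.
\end{proposition}

\begin{proof}
Let $\Omega\subset X(\R)$ be the semialgebraic set defined by the conditions on $\Ht(f)$, the sign of $\Delta$, the $\|\xi_i\|$, and the $|m_i|$. By Lagrange interpolation, $\Omega$ satisfies the bounds of Proposition~\ref{prop-equi} with $Q=A^{O(1)}$.

For $p\in S$, let $X_p$ be the set of points that come from flags with $f\in\Sigma_p$ and $v_p(m_i)<k$. Its boundary lies in the hypersurface $c_1c_2=0$, so it can be approximated in measure from inside and outside by unions of residue classes. Let $\mathcal N'$ be the sum of $\prod_{p\notin S}\nu_p(\bx)$ over the integer points of $\Omega$ that lie in every $X_p$.

We evaluate $\mathcal N'$ by Proposition~\ref{prop-equi} and Lemma~\ref{lem-mass}. The real orthogonal pairs of size $A$ have $\mu$-measure $18\pi^2A^4$. The conditions on the $m_i$ remove a proportion $o_P(1)$ of the total measure. Each local factor outside $S$ is $1+O(p^{-2})$. Hence $\mathcal N'$ equals the right side of the proposition.

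Requiring $f$ to be irreducible over $\Q_p$ for some $p\in S$ changes $\mathcal N'$ by a factor $1+o_P(1)$. By Lemma~\ref{lem-cubic}, $\mathcal N\le\mathcal N'$.

For the lower bound, impose this irreducibility. Call $p\notin S$ \emph{bad} for $\bx$ if $\bx$ is not good at $p$ or if $p^2\mid\Delta$. By Lemma~\ref{lem-good}, a point with no bad prime has weight $1$ and comes from an admissible flag. So it suffices to show that the points with a bad prime have total weight $o_P(1)A^4T^5$. We use the trivial bound, clear from \eqref{eq-cong}, that the points with given $(m_1,m_2,v)$ have total weight $\ll A^{O(1)}T^2$.

\medskip\noindent\emph{(i) Some $p\le A'$ is bad.}
By Lemma~\ref{lem-mass}, the points coming from flags with $p^2\nmid\Delta$ and $p\nmid(m_1,m_2)$ have measure $1-O(p^{-2})$, and $\nu_p\geq1$ on them. Since $\int\nu_p|\omega|_p\le1$, the complement has $\nu_p|\omega|_p$-measure $O(p^{-2})$. By \eqref{eq-cong}, the same is true of the set where $p$ divides two of $v,H_1,H_2$. So the bad set has measure $O(p^{-2})$.

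Choose $l$ with $A'^3\le p^l\le A'^4$. By the trivial bound, the points with $p^l\mid N$ have weight $\ll A^{O(1)}T^5/A'^3$. On the other points, $\nu_p$ and badness are determined modulo $p^{O(l)}$, and Proposition~\ref{prop-equi} gives weight $O(A^4T^5/p^2)+O(A'^{O(1)}T^{5-c})$. The sum over $P<p\le A'$ is acceptable.

\medskip\noindent\emph{(ii) We are not in case (i), and $\bx$ is not good at some $p>A'$.}
By the trivial bound, the points for which a prime exceeding $A'$ divides both $v$ and $N$ have weight $\ll A^{O(1)}T^5/A'$. Each remaining point has weight at most $1$. There are $\ll A^{O(1)}T^5/A'$ triples $(v,H_1,H_2)$ in which two entries share a prime exceeding $A'$.

By \eqref{eq-cong}, the prime-to-$S$ part of $m_i$ divides $H_{i'}^2-v^2H_i$. If these two numbers are nonzero, there are $\lesssim1$ choices for the $m_i$, and then $A^{O(1)}$ choices for the $G_i$. Exactly one of them vanishes for $\ll A^{O(1)}T^3$ triples, and both vanish for $\ll A^{O(1)}T$ triples, so those cases contribute $\lesssim A^{O(1)}T^4$. The total is $\lesssim A^{O(1)}T^5/A'$.

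\medskip\noindent\emph{(iii) The point $\bx$ is good outside $S$, and $p^2\mid\Delta$ for some $p>A'$.}
Then $f$ is integral and irreducible, and $|D|\ll T^6/A'^2$. By Proposition~\ref{prop-nonmax}, Lemma~\ref{lem-unif}, and Proposition~\ref{prop-tail}, there are $\lesssim A^4T^5A'^{-1/18}$ such points.
\end{proof}

\subsection{The proof of Theorems~\ref{thm-main} and~\ref{thm-gen}}\label{sec-end}

Compare Propositions~\ref{prop-first} and~\ref{prop-second}, and let $P\to\infty$. We obtain
\[\mathcal C\sim3^u\,V\prod_p{\rm Vol}(\Sigma_p)\prod_p(1+2b_p).\]

Let $r(f)$ be the number of totally ramified primes of $K$. If $D\neq1$, then $K$ is not a pure cubic field, and $\Sel(f)$ has exactly $3^{r(f)}$ rational classes. The fields with $D=1$ are negligible by Proposition~\ref{prop-tail}. We claim that
\[\#\mathcal F\sim V\prod_p{\rm Vol}(\Sigma_p),\qquad\sum_{f\in\mathcal F}3^{r(f)}\sim\#\mathcal F\prod_p(1+2a_p).\]
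Imposing only the local conditions and weights at $p\le P$ gives the truncated products, since there are $o(T^5)$ reducible polynomials. The remaining primes change each sum by
\[\ll\sum_q3^{\omega(q)}\sum_{f:\ q^2\mid\Delta}3^{r_P(f)},\]
where $q>1$ runs over squarefree integers with no prime factor in $S$, and $r_P$ counts the totally ramified primes in $S$. For $q\le T^{1/10}$, counting residue classes shows that the inner sum is $O(1)^{\omega(q)}T^5/q^2$. The larger $q$ contribute $o(T^5)$ by Proposition~\ref{prop-tail}. This proves the claim.

Adding the rational and non-rational classes and using \eqref{eq-sel}, we conclude that
\[\frac1{\#\mathcal F}\sum_{f\in\mathcal F}\#\Cl_3(K)\longrightarrow\prod_p(1+2b_p)+3^{-u}\prod_p(1+2a_p).\]
Summing over dyadic ranges of the height proves Theorem~\ref{thm-gen}. Theorem~\ref{thm-main} is the case in which $\Sigma_p$ consists of the maximal cubics that are not totally ramified, so that $a_p=b_p=0$. \qed

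\end{document}
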